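\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\CO}{\mathcal O}
\newcommand{\CL}{\mathcal L}
\newcommand{\CH}{\mathcal H}
\newcommand{\CF}{\mathcal F}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sw}{\mathsf w}
\newcommand{\sk}{\mathsf k}
\newcommand{\sC}{\mathsf C}
\newcommand{\sP}{\mathsf P}
\newcommand{\sd}{\mathsf d}

\title{Directed mean curvature flow in a weak random environment:\\ from the KPZ equation to the KPZ fixed point}
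\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a curve in the plane with normal velocity $\kappa+1+\sqrt\eps\,\eta$, where $\kappa$ is its curvature and $\eta$ is a smooth stationary field with finite range of dependence. Gerasimovi\v cs, Hairer and Matetski derived the KPZ equation from this model at times of order $\eps^{-2}$, for a periodic Gaussian environment and initial graphs of regularity above $7/3$. We couple the curve to the Cole--Hopf solution, with error $\eps^\gamma$, up to time $\eps^{-2-\gamma}$ for some $\gamma>0$. The environment need be neither Gaussian nor periodic, and the initial curve need not be a graph.

Two limit theorems follow. At times of order $\eps^{-2}$ the KPZ equation is obtained for every continuous initial profile of linear growth. On a polynomial range of longer time scales the curve converges to the KPZ fixed point, so that a flat front has Tracy--Widom fluctuations. The proof builds barriers for the arrival time of the curve and does not use regularity structures.
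\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let a region of the plane grow in such a way that its boundary has normal velocity $\kappa+1+\sqrt\eps\,\eta$. Here $\kappa$ is the curvature, with the sign that flattens the boundary, $\eta$ is a random field on the plane, and $\eps>0$ is small. If the region is the set below the graph of $u(t,\cdot)$, then
\begin{equation}\label{eq:MCF}
\partial_tu=\frac{\partial_x^2u}{1+(\partial_xu)^2}+\sqrt{1+(\partial_xu)^2}\,\bigl(1+\sqrt\eps\,\eta(x,u)\bigr)\;.
\end{equation}
Gerasimovi\v cs, Hairer and Matetski \cite[Thm.~1.1]{GHM} proved that, at times of order $\eps^{-2}$ and distances of order $\eps^{-1}$, the fluctuations of $u$ are governed by the KPZ equation
\begin{equation}\label{eq:KPZ}
\partial_t\fh=\partial_x^2\fh+\tfrac12(\partial_x\fh)^2+\nu\,\partial_x\fh+\xi\;,
\end{equation}
where $\xi$ is a space-time white noise. We always mean the Cole--Hopf solution $\fh=2\log\CZ$, with $\partial_t\CZ=\partial_x^2\CZ+\nu\partial_x\CZ+\frac12\CZ\xi$ in the It\^o sense. The process $\fh(t,x-\nu t)$ solves \eqref{eq:KPZ} without the transport term.

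In \cite{GHM} the field $\eta$ is a mollified white noise of period $\eps^{-1}$ in $x$. The initial curve is a graph obeying a scale of H\"older bounds up to an exponent larger than $7/3$. The macroscopic time is bounded, and no rate is given. The authors raise the question of lowering the exponent $7/3$ and mention non-Gaussian fields as a possible extension. We remove all of these restrictions.

Fix $\sP\in[1,\infty]$. If $\sP<\infty$, fields and initial data have period $\sP/\eps$ in $x$ (period $\sP$ after rescaling), and distances are measured on the cylinder. If $\sP=\infty$, there is no periodicity.

\begin{assumption}\label{ass}
The field $\eta$ is smooth, stationary and centred. For some $r\ge1$, the restrictions of $\eta$ and its derivatives to any two sets at distance at least $r$ are independent. One has $\E|\partial^\beta\eta(0)|^p\le C_{\beta,p}$ for all $\beta$ and $p$. The covariance $\sC(z)=\E\,\eta(0)\eta(z)$ has integral $1$ over the plane or the cylinder. The law of $\eta$ may depend on $\eps$, but $r$ and $C_{\beta,p}$ may not.
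\end{assumption}

Any other positive value of $\int\sC$ can be absorbed into $\eps$. Examples are the field of \cite{GHM}, bounded smooth functions of it, and Poisson shot noise, after centring and normalising. With $G(x,y)=\mathbf 1_{y>0}(4\pi y)^{-1/2}e^{-x^2/4y}$, we set
\begin{equation}\label{eq:constants}
c_2=\int_{\R^2}G\,\bigl(\tfrac12\sC+\partial_y\sC\bigr)\;,\qquad
\nu=-\int_{\R^2}G\,\partial_x\bigl(\sC+\tfrac y2\,\sC-2y\,\partial_y^2\sC\bigr)\;.
\end{equation}

On the whole plane the curve need not remain a graph, so we work with weak (viscosity) solutions. These are sets $S\subset[0,t_*)\times\R^2$, described in Definition~\ref{def:weak}, and they include classical solutions and level set flows. Let $S^+$ be the closure of $S$ and $S^-$ the closure of its complement. The curve lies between the heights
\[
u^-(t,x)=\inf\{y:(t,x,y)\in S^-\}\quad\le\quad u^+(t,x)=\sup\{y:(t,x,y)\in S^+\}\;,
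\]
which both equal $u$ for a solution of \eqref{eq:MCF}. Given a speed $v_\eps$, we put
\[
\fu^\pm_\eps(t,x)=u^\pm(\eps^{-2}t,\eps^{-1}x)-v_\eps\eps^{-2}t\;.
\]
Our main result is the following strong approximation.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold and let $\gamma=1/2000$. For all small $\eps$ there are a constant $v_\eps=1+c_2\eps+O(\eps^{3/2})$ and a coupling of $\eta$ with a white noise $\xi$ that have the following property. Let $g$ be a function with $|g(0)|+\operatorname{Lip}(g)\le\eps^{-\gamma}$, and let $\fh$ solve \eqref{eq:KPZ} with initial condition $g$. For every $N$, outside an event of probability at most $C_N\eps^N$, every weak solution satisfies
\[
\fu_\eps^+(0,\cdot)\le g\ \Longrightarrow\ \fu^+_\eps\le\fh+\eps^\gamma\;,\qquad\quad
\fu_\eps^-(0,\cdot)\ge g\ \Longrightarrow\ \fu^-_\eps\ge\fh-\eps^\gamma\;,
\]
at all $(t,x)$ with $t\le\eps^{-\gamma}$ and $|x|\le\eps^{-1}$ at which it is defined. If $\eta=\rho*W$ for a white noise $W$ and a fixed $\rho\in\mathcal C_c^\infty$ of integral $1$, one can take for $\xi$ the parabolic rescaling of $W$.
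\end{theorem}

In the next two statements the initial sets are deterministic, and we choose for each $\eps$ a measurable weak solution defined for all times.

\begin{theorem}\label{thm:KPZ}
Let Assumption~\ref{ass} hold. Suppose that $\fu_\eps^\pm(0,\cdot)$ converge locally uniformly to a continuous function $h^0$, and that $|\fu^\pm_\eps(0,x)|\le C(1+|x|)$. Let $\fh$ solve \eqref{eq:KPZ} with initial condition $h^0$. Then, under the above coupling, $\fu_\eps^\pm-\fh\to0$ in probability, locally uniformly on $\R_+\times\R$.

If moreover $\sP<\infty$ and the initial curve is a $\mathcal C^{2,\alpha}$ graph of slope at most $1$, then the lifespan $t_*$ of the classical solution of \eqref{eq:MCF} satisfies $\eps^2t_*\to\infty$ in probability, and the convergence holds for this solution.
\end{theorem}

The hypotheses of \cite[Thm.~1.1]{GHM} imply those of Theorem~\ref{thm:KPZ}, so we recover that result, subject to Remark~\ref{rem:nu} on the value of $\nu$. Since Theorem~\ref{thm:main} reaches macroscopic times that grow like a power of $\eps^{-1}$, it also shows what happens after the regime of the KPZ equation.

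\begin{theorem}\label{thm:FP}
Let Assumption~\ref{ass} hold with $\sP=\infty$. Let $\Lambda=\Lambda_\eps\to\infty$ with $\Lambda\le\eps^{-\gamma/4}$, and set
\[
\mathfrak v^\pm_\eps(t,x)=\frac2\Lambda\Bigl(\fu^\pm_\eps\bigl(\Lambda^3t,\Lambda^2x-\nu\Lambda^3t\bigr)+\frac{\Lambda^3t}{384}\Bigr)\;.
\]
If $\mathfrak v^\pm_\eps(0,\cdot)$ converge uniformly to a uniformly continuous function $\mathfrak f$, then $\mathfrak v^\pm_\eps$ converge in law, locally uniformly on $(0,\infty)\times\R$, to the KPZ fixed point \cite{MQR} started from $\mathfrak f$. In particular, if the initial curve is the horizontal axis, then $\P(\mathfrak v^\pm_\eps(1,0)\le s)\to F_{\rm GOE}(2^{2/3}s)$.
\end{theorem}

Thus, at any time $t=\eps^{-2-\alpha}$ with $0<\alpha\le3\gamma/4$, a flat front has Tracy--Widom fluctuations of size $(\eps^2t)^{1/3}$. Limits of this kind, just beyond the intermediate disorder scale of \cite{AKQ}, are known for lattice polymers \cite{KQ,Ran}, by comparison with the log-gamma polymer. We know of no earlier one for a curvature flow. Convergence to the fixed point at fixed $\eps$ remains open, and we do not treat bounded initial regions. The exponent $\gamma$ is not optimised; for the mollified KPZ equation the sharp rate was found in \cite{GHS}.

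\begin{remark}\label{rem:nu}
If the mollifier is even in $x$, both \eqref{eq:constants} and \cite[Eq.~1.3]{GHM} give $\nu=0$. For other mollifiers the two expressions differ. In \cite[App.~A]{GHM} a family of constants is discarded because $\partial_xG$ is odd. That cancellation takes place when $\sC$ is even in $x$, whereas a general covariance is only even in $z$. Our formula is proved in Appendix~\ref{app:constants}. As a check, it equals the derivative of $c_2$ under a rotation of the front: replace $\sC$ by $x\partial_y\sC-y\partial_x\sC$ in the formula for $c_2$ and use $xG=-2y\partial_xG$.
\end{remark}

\subsection{The arrival time}

The analysis of \cite{GHM}, like the weak universality results \cite{HQ,HS,KWX}, rests on regularity structures. Its main difficulty is that the noise in \eqref{eq:MCF} is evaluated on the solution. We describe the curve by the time at which it reaches a point. In this formulation the noise is a fixed function, and an error can be corrected by a delay. Arrival times are the basic tool in the homogenisation of such flows \cite{AC,Fel,FI}, where they yield upper bounds on fluctuations.

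We look for an arrival time of the form $(y-h(x,y))/v_\eps$ and treat $y$ as a time variable. To leading order $h$ solves the KPZ equation with smooth noise. Put $\delta=\sqrt\eps$. The derivatives of $h$ have size $\delta$ and $y$ ranges up to about $\delta^{-4}$, so the equation must be solved up to an error $o(\delta^4)$. The key observation is that, after multiplication by $e^{h/2}$, the remaining quadratic and cubic terms that contain no noise are total derivatives, up to quartic terms. The terms that contain noise can be split into martingale increments and terms of higher order. Only quartic terms then have to be averaged, and any polynomial rate of averaging is enough for them. This gives an approximate solution on a short macroscopic interval. We restart it many times from the Cole--Hopf solution, and the comparison principle shows that the errors merely add up.

Several ingredients are borrowed. The use of correctors together with comparison is the perturbed test function method \cite{Evans}, and the restarting scheme follows the logic of \cite{BS}. Approximate Cole--Hopf transforms, combined with a Boltzmann--Gibbs principle, appear in \cite{DT,FQ,Yang23}. A growth model is compared with a polymer through a maximum principle in \cite{AdCh}, and \cite{Yang20} treats continuous initial data for the models of \cite{HQ}. Theorem~\ref{thm:FP} uses the convergence of the KPZ equation to the fixed point \cite{QS,Vir}, in the form proved by Wu \cite{Wu}.

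\subsection{Outline of the paper}

Section~\ref{sec:algebra} expands the equation for the arrival time and decomposes its nonlinearity. Section~\ref{sec:approx} constructs an approximate solution on one strip, and Section~\ref{sec:compare} compares it with the Cole--Hopf solution. In Section~\ref{sec:application} we patch the strips together, build barriers, and prove the three theorems. Appendix~\ref{app:constants} computes $c_2$ and $\nu$. Appendix~\ref{app:KPZ} proves a regularity estimate for \eqref{eq:KPZ}.

\subsection{Notation and definitions}

Throughout, $\delta=\sqrt\eps$ is small. We write $z=(x,y)$, call $y$ the height of $z$, and set $\CL=\partial_y-\partial_x^2$. Convolution is over $\R^2$. The $\sigma$-algebra $\CF_y$ is generated by $\eta$ at heights at most $y$, and $\|\cdot\|_p$ is the norm of $L^p(\P)$, with $p\ge2$. A statement holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(\eps^N)$ for every $N$. Implicit constants depend only on the constants in Assumption~\ref{ass} and on indices such as $p$, $\beta$, $N$. We fix scales
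\[
\ell\in[\delta^{-1/5},2\delta^{-1/5}]\;,\qquad T\in[\delta^{-4+1/50},2\delta^{-4+1/50}]\;,\qquad\tau=\eps^2T\;,
\]
such that $\ell$ divides $T$ and, if $\sP<\infty$, the period $\sP/\eps$. Note that $\delta T^{1/4}=\tau^{1/4}\asymp\delta^{1/200}$ and that $\sqrt T$ is much smaller than the period.

A \emph{profile} is a smooth deterministic function $f$ such that
\begin{equation}\label{eq:profile}
|f(x)-f(x')|\le1+2|x-x'|/\sqrt T\;,\qquad|f^{(j)}|\le C_j\delta^{3/2}\quad(j\ge1)\;.
\end{equation}
Its weight $\sw=e^{f/2}$ satisfies $\sw(x')\lesssim\sw(x)e^{|x-x'|/\sqrt T}$. For a smooth random field $X$ we write $X=\CO(\lambda\sw)$ if
\[
\|\partial^\beta X(z)\|_p\lesssim\lambda\,\sw(x)\qquad\text{for all $\beta$ and $p$}\;,
\]
uniformly in $z$ and in the profile. We define $X=\CO(\lambda)$ in the same way. By H\"older's inequality such bounds can be multiplied. By Sobolev's embedding and a union bound, $X=\CO(\lambda)$ implies that w.o.p.\ any given derivative of $X$ is at most $\delta^{-\alpha}\lambda$ on a region of polynomial size, for any fixed $\alpha>0$.

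We use freely that the stochastic heat equation, started from a positive continuous function of at most exponential growth, has a unique solution. This solution is continuous, strictly positive, Markov, and monotone in the initial condition \cite{BC,Mue,Shi}.

\section{Algebraic framework}\label{sec:algebra}

\subsection{Expansion of the equation}

Let $a=1+\delta\eta$. For a function $\Phi$ on the plane, set
\[
\CH[\Phi]=a|\nabla\Phi|-\langle\mathbf e,D^2\Phi\,\mathbf e\rangle\;,
\]
where $\mathbf e$ is a unit vector orthogonal to $\nabla\Phi$. The sets $\{\Phi\le vt\}$ move according to our law exactly when $\CH[\Phi]=v$. For $\Phi=y-h$ with $h_y<1$, writing $\varpi=h_x/(1-h_y)$, we have
\begin{equation}\label{eq:H}
H[h]:=\CH[y-h]=\frac{h_{xx}+2\varpi h_{xy}+\varpi^2h_{yy}}{1+\varpi^2}+(1+\delta\eta)\sqrt{(1-h_y)^2+h_x^2}\;.
\end{equation}
This is a smooth function of $\delta\eta$, $\nabla h$ and $\nabla^2h$ near the origin. Up to quartic terms, the fraction equals $h_{xx}+2h_x(1+h_y)h_{xy}+h_x^2(h_{yy}-h_{xx})$ and the square root equals $1-h_y+\frac12h_x^2+\frac12h_x^2h_y$. The Taylor polynomial of degree $4$ of $H$ is therefore $1-\CL h+\frac12h_x^2+V$, where $V=V_1+V_2$ and
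\begin{align*}
V_1&=\delta\eta\,\bigl(1-h_y+\tfrac12h_x^2+\tfrac12h_x^2h_y\bigr)\;,\\
V_2&=\partial_y(h_x^2)+\tfrac12h_x^2h_y+\partial_y(h_x^2h_y)-\tfrac13\partial_x(h_x^3)+V_4\;.
\end{align*}
Here $V_4$ is a homogeneous quartic polynomial in $\nabla h$ and $\nabla^2h$. Given a constant $c=O(\delta^2)$, we define
\begin{equation}\label{eq:D}
Z=e^{h/2}\;,\qquad D=\CL h-\tfrac12h_x^2-V+c\;,\qquad\text{so that}\quad DZ=2\CL Z-(V-c)Z\;.
\end{equation}
We call $D$ the \emph{defect} of $h$. Wherever $|\delta\eta|$, $|\nabla h|$ and $|\nabla^2h|$ are at most $\delta^{9/10}$, one has
\begin{equation}\label{eq:HD}
|H[h]-(1+c)|\le|D|+C\delta^{9/2}\;.
\end{equation}
The cancellation mentioned in the introduction is the identity
\begin{equation}\label{eq:cancel}
V_2Z=\partial_y\bigl((h_x^2+h_x^2h_y)Z\bigr)-\tfrac13\partial_x(h_x^3Z)+\bigl(V_4-\tfrac12h_x^2h_y^2+\tfrac16h_x^4\bigr)Z\;,
\end{equation}
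which follows from $\nabla Z=\frac12Z\nabla h$.

\subsection{Local expressions}

Fix a smooth non-increasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $m\ge1$ let $K_m=\chi(y-m)G$ and $\Gamma_m=-\chi'(y-m)G$. Then $\Gamma_m$ is a smooth probability density supported at heights in $[m,m+1]$, and
\begin{equation}\label{eq:parametrix}
F=K_m*\CL F+\Gamma_m*F
\end{equation}
for smooth $F$ of moderate growth.

\begin{definition}
A \emph{local expression} of \emph{order} $j+k+l$ is a functional
\[
A(z)=\delta^{j+k}\int\Xi_\zeta(z)\prod_{i=1}^l\partial^{\beta_i}h(z-\zeta_i')\,\mu(d\zeta,d\zeta')\;,\qquad\Xi_\zeta(z)=\prod_{i=1}^k\partial^{\alpha_i}\eta(z-\zeta_i)\;,
\]
with $j,k,l\ge0$ and all $\beta_i\neq0$. Here $\mu$ is a deterministic finite signed measure on the shifts $\zeta_i,\zeta_i'\in\R^2$. The heights of the shifts are nonnegative. These heights, and all exponential moments of $|\mu|$, are bounded uniformly in $\eps$. We call $A$ \emph{noise-free} if $k=0$.

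A \emph{split expression} of order $j+k+l$ is a functional
\begin{equation}\label{eq:split}
\delta^{j+k}\,(\Gamma_m*Z)(z)\int\Xi_\zeta(z)\prod_{i=1}^l(\Gamma_m*\partial^{\beta_i}h)(z-\zeta_i')\,\mu(d\zeta,d\zeta')\;,
\end{equation}
where $m\ge r$ is independent of $\eps$ and the heights of the $\zeta_i$ are at most $m-r$. Replacing $\Xi_\zeta$ by $\Xi_\zeta-\E\,\Xi_\zeta$ gives a \emph{centred} split expression.
\end{definition}

Finite sums of local expressions are closed under products, derivatives, and convolution with $K_m$ or $\Gamma_m$. If $h$ is adapted to $(\CF_y)$, all factors in \eqref{eq:split} other than $\Xi_\zeta$ are $\CF_{y-m}$-measurable, while $\Xi_\zeta(z)$ is independent of $\CF_{y-m}$.

For the rest of this section, $h$ is a smooth random field on a horizontal strip, and
\begin{equation}\label{eq:standing}
\nabla h=\CO(\delta)\;,\qquad Z=\CO(\sw)\;,\qquad\nabla D=\CO(\lambda)\quad\text{for some }\lambda\le\delta\;.
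\end{equation}
Conclusions hold on the same strip with its lower edge raised by a constant. A local expression of order $n$ is then $\CO(\delta^n)$.

We use two substitution rules. For $\beta\ne0$, \eqref{eq:D} and \eqref{eq:parametrix} give
\begin{equation}\label{eq:rule1}
\partial^\beta h=\Gamma_m*\partial^\beta h+\delta K_m*\partial^\beta\eta+K_m*\partial^\beta\bigl(\tfrac12h_x^2+V-\delta\eta\bigr)+K_m*\partial^\beta D\;.
\end{equation}
The third term is a sum of local expressions of order at least $2$, and the constant $c$ has dropped out. Next, $Z(z-\zeta)=Z(z)e^\sigma$ with $\sigma=-\frac12\int_0^1\zeta\cdot\nabla h(z-s\zeta)\,ds$. We expand $e^\sigma$ to fourth order. After multiplication by $Z(z)$, the remainder is $\sigma^5$ times a weighted average of $Z(z)^{1-s}Z(z-\zeta)^s$ over $s\in[0,1]$. Hence
\begin{equation}\label{eq:rule2}
\Gamma_m*Z=(1+B_m)Z+\CO(\delta^5\sw)\;,
\end{equation}
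where $B_m$ is a sum of noise-free local expressions of orders $1$ to $4$.

\begin{lemma}\label{lem:split}
Let $A$ be a local expression of order $n$ with $k$ noise factors, and suppose that $n\ge2$ or $A=\delta\eta$. Up to an error $\CO((\delta^5+\delta\lambda)\sw)$, the product $AZ$ is a finite sum of split expressions of orders between $n$ and $4$, each with at least $k$ noise factors. The sum is the same functional for all $h$ and $c$. For $A=\delta\eta$, its only term of order $1$ is $\delta\eta\,\Gamma_r*Z$.
\end{lemma}

\begin{proof}
We use downward induction on $n$ and, for given $n$, induction on the number $l$ of factors of $h$. If $n\ge5$, then $AZ$ is part of the error. Otherwise choose $m\ge r$ such that the noise shifts of $A$ have heights at most $m-r$, with $m=r$ for $A=\delta\eta$. Substitute \eqref{eq:rule1} for each of the $l$ factors and expand.

Let $A'$ be the term in which every factor is replaced by the first summand of \eqref{eq:rule1}. Terms containing $D$ occur only if $l\ge1$, hence $n\ge2$, and they are $\CO(\delta\lambda)$. Every other term is a local expression with at least $k$ noise factors. It has either a higher order, or the same order and fewer factors of $h$, so the induction hypothesis applies to it. Finally, \eqref{eq:rule2} gives
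\[
A'Z=A'\,\Gamma_m*Z-A'B_mZ+\CO(\delta^5\sw)\;.
\]
The first term is split, and $A'B_m$ consists of expressions of order greater than $n$.
\end{proof}

\subsection{Decomposition of the nonlinearity}

\begin{proposition}\label{prop:decomp}
Under \eqref{eq:standing} one has
\begin{equation}\label{eq:decomp}
\begin{split}
VZ={}&\delta\eta\,\Gamma_r*Z+M+2\nu\delta^2Z_x+\partial_xJ_1+\partial_yJ_2\\
&+(c_2\delta^2+c_3\delta^3+A_4)Z+\CO\bigl((\delta^5+\delta\lambda)\sw\bigr)\;.
\end{split}
\end{equation}
Here $M$ is a sum of centred split expressions of order at least $2$. The fields $J_1$ and $J_2$ are sums of split expressions of orders at least $3$ and at least $2$ respectively. The field $A_4$ is a sum of noise-free local expressions of order $4$. The constants $c_2$, $\nu$ are given by \eqref{eq:constants}, and $c_3$ is bounded. None of these functionals or constants depends on $h$ or $c$.
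\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:split} to the terms of $V_1$, and write $\Xi_\zeta=(\Xi_\zeta-\E\,\Xi_\zeta)+\E\,\Xi_\zeta$ in each split expression of order at least $2$. The centred parts form $M$. The expectation vanishes if there is only one noise factor, and by stationarity it does not depend on $z$. The remaining parts are thus of the form $\delta^2A\,\Gamma_m*Z$ with $A$ noise-free. Using \eqref{eq:rule2} once more and sorting by order, we obtain
\begin{equation}\label{eq:V1}
V_1Z=\delta\eta\,\Gamma_r*Z+M+\bigl(c_2\delta^2+c_3\delta^3+\delta^2A_1+A_4'\bigr)Z+\CO\bigl((\delta^5+\delta\lambda)\sw\bigr)\;.
\end{equation}
Here $c_2,c_3$ are bounded constants, $A_1$ is noise-free, linear in $h$ and of order $1$, and $A_4'$ is noise-free of order $4$.

Since $\partial^\beta h(z-\zeta)=\partial^\beta h(z)-\operatorname{div}\int_0^1\zeta\,\partial^\beta h(z-s\zeta)\,ds$, we can write
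\begin{equation}\label{eq:A1}
A_1=\nu h_x+\nu'h_y+\operatorname{div}A_1'
\end{equation}
with bounded constants $\nu,\nu'$ and a vector $A_1'$ of the same kind as $A_1$. Derivatives $\partial^\beta h$ with $|\beta|\ge2$ are included in the last term. Consequently
\[
\delta^2A_1Z=2\nu\delta^2Z_x+\partial_y(2\nu'\delta^2Z)+\operatorname{div}(\delta^2A_1'Z)-\tfrac12\delta^2(A_1'\cdot\nabla h)Z\;.
\]
Now add \eqref{eq:cancel}, and collect all noise-free terms of order $4$ into $A_4$. The terms under $\partial_x$, other than $2\nu\delta^2Z$, have order at least $3$. Those under $\partial_y$ have order at least $2$. Lemma~\ref{lem:split} turns them into $J_1$ and $J_2$; recall that $\CO(\cdot)$ controls derivatives. The values of $c_2$ and $\nu$ are computed in Appendix~\ref{app:constants}.
\end{proof}

\section{Construction of an approximate solution}\label{sec:approx}

In this section we fix a profile $f$ and work on the strip $0\le y\le2T$.

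\subsection{A martingale bound}

For a kernel $\sk$ supported in $\{y\ge0\}$, let $|\sk|_q$ be the norm of $e^{2|x|/\sqrt T}\sk$ in $L^q(\R\times[0,2T])$.

\begin{lemma}\label{lem:mart}
Let $m,R\ge r$. Suppose that $\Xi(z)$ is centred and determined by $\eta$ and its derivatives on $z+[-R,R]\times[r-m,0]$. Suppose that $B(z)$ is $\CF_{y-m}$-measurable and vanishes for $y<0$. Then
\[
\|\sk*(\Xi B)(z)\|_p\lesssim\sqrt{mR}\;|\sk|_2\;\sw(x)\,\sup_{z'}\|(\Xi B/\sw)(z')\|_p\;.
\]
\end{lemma}

\begin{proof}
Cut the horizontal axis into consecutive intervals $I_j$ of length $\sqrt T$, with $x\in I_0$. On $I_j$ we have $\sw\lesssim e^{|j|}\sw(x)$. By Cauchy--Schwarz,
\[
\sum_je^{|j|}\|\sk(z-\cdot)\|_{L^2(I_j\times[0,y])}\lesssim|\sk|_2\;.
\]
It is therefore enough to treat one rectangle $I_j\times[0,y]$, without weights.

Write the integral over this rectangle as an integral, over one cell, of sums over translates of the lattice $3R\Z\times m\Z$. List the points of such a sum row by row, from the bottom. At a point $z'$ of height $y'$, the variable $B(z')$ and all terms of earlier rows are $\CF_{y'-m}$-measurable. The box of $z'$ is at distance at least $r$ from the heights below $y'-m$ and from the other boxes in its row. This remains true on the cylinder, because a row with two points forces $3R\le\sqrt T$. The terms $d_i$ of the sum are thus martingale differences, and Burkholder's inequality gives $\|\sum d_i\|_p^2\lesssim\sum\|d_i\|_p^2$. Minkowski's inequality and Cauchy--Schwarz over the cell, of area $3mR$, finish the proof.
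\end{proof}

Let $G^\nu(x,y)=G(x+\nu\delta^2y,y)$, the fundamental solution of $\CL-\nu\delta^2\partial_x$. Set $K^\nu_m=\chi(y-m)G^\nu$ and $G^\nu_m=G^\nu-K_m^\nu$. Since $\delta^2y\lesssim\sqrt y$ on our strip, $G^\nu$ obeys the usual Gaussian bounds. For $m\ge1$ and $\beta\neq0$ they give
\begin{equation}\label{eq:kernels}
\begin{gathered}
|G^\nu|_2\lesssim T^{1/4}\;,\qquad|\partial^\beta G_m^\nu|_2\lesssim m^{-1/4}\;,\qquad|K_m^\nu|_1\lesssim m\;,\\
|\partial_xG_1^\nu|_1\lesssim T^{1/2}\;,\qquad|\partial^\beta G_1^\nu|_1\lesssim\log T\quad\text{if }\partial^\beta\ne\partial_x\;.
\end{gathered}
\end{equation}
To estimate a derivative of $G^\nu*F$ we always use
\begin{equation}\label{eq:nearfar}
\partial^\beta(G^\nu*F)=K^\nu_m*\partial^\beta F+\partial^\beta G_m^\nu*F\;,
\end{equation}
with $m=1$ unless stated otherwise.

\subsection{The truncated equation}

Let $\phi=K_\ell^\nu*\eta$. Then $\partial^\beta\phi=K_1^\nu*\partial^\beta\eta+\partial^\beta(G_1^\nu-G_\ell^\nu)*\eta$, so Lemma~\ref{lem:mart} gives $\nabla\phi=\CO(1)$. Let $\delta^4\Theta$ be the value of $A_4$ at $h=\delta\phi$. The field $\Theta$ is stationary and $\CO(1)$. We set
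\begin{equation}\label{eq:speed}
c_4=\E\,\Theta\;,\qquad c=c_2\delta^2+c_3\delta^3+c_4\delta^4\;,\qquad v_\eps=1+c\;,\qquad M'=\delta^4(\Theta-c_4)\,\Gamma_{2\ell}*Z\;.
\end{equation}

We define the approximate solution by keeping the explicit terms of \eqref{eq:decomp} and truncating them. Each factor $\Gamma_m*\partial^\beta h$ of a split expression can be written as $\partial^{\beta'}\Gamma_m*\partial h$, with $\partial\in\{\partial_x,\partial_y\}$. Replace $\partial h$ there by its projection onto $[-\delta^{9/10},\delta^{9/10}]$. This turns $M,J_1,J_2$ into functionals $\hat M,\hat J_1,\hat J_2$.

Let $\theta(y)=1-\chi(y-3\ell)$. Let $\psi:\R\to[\frac14,4]$ be smooth, with bounded derivatives, and equal to the identity on $[\frac12,2]$. Define $Z_0(x,y)=\int G^\nu(x-x',y)e^{f(x')/2}dx'$ and
\begin{equation}\label{eq:scheme}
\begin{gathered}
Z_1=\tfrac\delta2\,G^\nu*(\theta\eta\,\Gamma_r*Z)\;,\qquad
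Z_2=\tfrac12\,G^\nu*\bigl(\theta(\hat M+M')+\partial_x(\theta\hat J_1)+\partial_y(\theta\hat J_2)\bigr)\;,\\
\tilde Z=Z_0+Z_1+Z_2\;,\qquad Z=Z_0\,\psi(\tilde Z/Z_0)\;,\qquad h=2\log Z\;.
\end{gathered}
\end{equation}
The sources vanish for $y\le3\ell$. At height $y$ they involve $Z$ only at heights in $[0,y-r]$. Hence \eqref{eq:scheme} determines $h$ successively on strips of width $r$. The result is smooth and adapted, and is a function of $f$ and of $\eta$ on $\{y\ge r\}$. By \eqref{eq:profile} we have the deterministic bounds $Z\asymp Z_0\asymp\sw$ and $\nabla Z_0=\CO(\delta^{3/2}\sw)$.

\begin{lemma}\label{lem:apriori}
One has
\begin{equation}\label{eq:apriori}
Z_1=\CO(\tau^{1/4}\sw)\;,\quad\nabla Z_1=\CO(\delta\sw)\;,\quad Z_2=\CO(\delta^{2/3}\sw)\;,\quad\nabla Z_2=\CO(\delta^{3/2}\sw)\;.
\end{equation}
Moreover $\nabla h=\CO(\delta)$ and $h-2\log Z_0=\CO(\tau^{1/4})$. The differences $Z-\tilde Z$, $\theta(\hat M-M)$ and $\theta(\hat J_i-J_i)$ are $\CO(\delta^N\sw)$ for every $N$.
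\end{lemma}

\begin{proof}
Derivatives of $\Gamma_m*Z$ and of the truncated factors fall on $\Gamma_m$. So, with no information on the solution, $\Gamma_m*Z=\CO(\sw)$, and a truncated split expression of order $n$ is $\CO(\delta^{9n/10}\sw)$. The bounds on $Z_1$ now follow from Lemma~\ref{lem:mart}, \eqref{eq:kernels} and \eqref{eq:nearfar}.

For $\hat M$ we apply Lemma~\ref{lem:mart} at fixed shifts, with $R=r+\max|\zeta_i|$, and integrate against $|\mu|$. This gives $\|\sk*(\theta\hat M)\|_p\lesssim\delta^{9/5}|\sk|_2\sw$.

The field $\Theta$ is an integral of products of at most four noise factors, with shifts of height at most $\ell+C\le2\ell-r$. The corresponding measure has mass $O(\ell^4)$, and $\sqrt R$ has integral $O(\ell^{9/2})$ against its total variation. The same argument with $m=2\ell$ therefore gives $\|\sk*(\theta M')\|_p\lesssim\delta^4\ell^5|\sk|_2\sw\lesssim\delta^3|\sk|_2\sw$. Also $\theta M'=\CO(\delta^4\sw)$.

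For $\hat J_1$ and $\hat J_2$ we use \eqref{eq:nearfar} and the $L^1$ bounds in \eqref{eq:kernels}. Altogether
\[
\|Z_2/\sw\|_p\lesssim\delta^{9/5}T^{1/4}+\delta^{27/10}T^{1/2}+\delta^{9/5}\log T\lesssim\delta^{2/3}\;,\qquad\|\partial^\beta Z_2/\sw\|_p\lesssim\delta^{9/5}\log T
\]
for $\beta\ne0$. This proves \eqref{eq:apriori}.

It follows that $\tilde Z/Z_0-1=\CO(\tau^{1/4})$ and $\nabla(\tilde Z/Z_0)=\CO(\delta)$. The chain rule gives the bounds on $h$. At any given point we have w.o.p.\ $|\tilde Z/Z_0-1|<\frac12$ and $|\nabla h|<\delta^{9/10}$, so that neither truncation acts. The last claim follows by H\"older's inequality.
\end{proof}

\subsection{The defect}

\begin{proposition}\label{prop:defect}
With $c$ as in \eqref{eq:speed}, the field $h$ satisfies $D=\CO(\delta^{4+1/20})$ for $5\ell\le y\le2T$.
\end{proposition}

\begin{proof}
We first linearise $h$. Let $y\ge4\ell+2$ and $\beta\ne0$. We apply \eqref{eq:nearfar} to $Z_1$ with $m=\ell$, writing $B=\Gamma_r*Z$. By Lemma~\ref{lem:mart}, the second term has $L^p$ norm $O(\delta\ell^{-1/4}\sw)$. In the first term $\theta=1$. There $\nabla B=\CO(\delta\sw)$, and $B(z-\zeta)-Z(z)$ has $L^p$ norm $O(\delta(1+|\zeta|)e^{|\zeta|/\sqrt T}\sw)$. Replacing $\partial^\beta(\eta B)(z-\zeta)$ by $Z(z)\,\partial^\beta\eta(z-\zeta)$ therefore costs $O(\delta^2\ell^2\sw)$. Hence
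\[
\|\partial^\beta Z_1-\tfrac\delta2Z\,\partial^\beta\phi\|_p\lesssim(\delta\ell^{-1/4}+\delta^2\ell^2)\,\sw\lesssim\delta^{1+1/20}\sw\;.
\]
Lemma~\ref{lem:apriori} gives $\partial^\beta Z=\partial^\beta Z_1+\CO(\delta^{3/2}\sw)$, and the chain rule gives $\partial^\beta Z=\frac12Z\partial^\beta h+\CO(\delta^2\sw)$. We conclude that $\nabla h=\delta\nabla\phi+\CO(\delta^{1+1/20})$. Since $\Gamma_{2\ell}*Z-Z=\CO(\delta\ell\sw)$, it follows that for $y\ge4\ell+C$
\begin{equation}\label{eq:BG}
A_4Z=c_4\delta^4Z+M'+\CO(\delta^{4+1/20}\sw)\;.
\end{equation}

At these heights, \eqref{eq:scheme} and Lemma~\ref{lem:apriori} yield
\[
2\CL Z=2\nu\delta^2Z_x+\delta\eta\,\Gamma_r*Z+M+M'+\partial_xJ_1+\partial_yJ_2+\CO(\delta^5\sw)\;.
\]
Suppose that $D=\CO(\lambda)$, with $\lambda\le\delta$, above some height $y_1\ge4\ell+C$. By \eqref{eq:decomp} and \eqref{eq:BG}, the last display equals $(V-c)Z+\CO((\delta^{4+1/20}+\delta\lambda)\sw)$ above height $y_1+C$. By \eqref{eq:D}, we then have $D=\CO(\delta^{4+1/20}+\delta\lambda)$ there. The bound $D=\CO(\delta)$ holds because $\nabla h=\CO(\delta)$, so four iterations prove the claim.
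\end{proof}

\section{Comparison with the Cole--Hopf solution}\label{sec:compare}

\subsection{Coupling of the noises}

We call the squares of the grid $\ell\Z^2$ \emph{blocks}.

\begin{lemma}\label{lem:coupling}
There is a coupling of $\eta$ with a white noise $W$, invariant in law under $\ell\Z^2$, with the following properties.
\begin{enumerate}
\item[(a)] The restrictions of $(\eta,W)$ to two unions of blocks at distance at least $r$ are independent.
\item[(b)] The restriction $W|_{y<0}$ is independent of the pair $(W|_{y>0},\eta|_{y\ge r})$.
\item[(c)] For every block $Q$ one has $\|\int_Q\eta-W(Q)\|_p\lesssim\ell^{3/4}$.
\end{enumerate}
If $\eta=\rho*W$ as in Theorem~\ref{thm:main} and $r$ is large enough, the given $W$ has these properties.
\end{lemma}

\begin{proof}
In the Gaussian case (a) and (b) are clear, and the variable in (c) has variance $O(\ell)$.

In general, place $n=\lfloor\sqrt\ell\rfloor$ congruent horizontal rectangles in $Q$, at distance at least $r$ from each other and from $\partial Q$, leaving an area $O(\ell^{3/2})$ uncovered. The integrals $X_1,\dots,X_n$ of $\eta$ over them are i.i.d. By Lemma~\ref{lem:mart}, both $\|X_i\|_p$ and $\|\int_Q\eta-\sum X_i\|_p$ are $O(\ell^{3/4})$. Since $\int\sC=1$, the variance of $\sum X_i$ is $\ell^2(1+O(\ell^{-1/2}))$.

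We use the following theorem of Bobkov \cite{Bob}. If $X_i'$ are independent and centred with $\sum\E(X_i')^2=1$, then the $p$-Wasserstein distance from $\sum X_i'$ to the standard normal law is at most $C_p(\sum\E|X_i'|^{p+2})^{1/p}$. For the normalised $X_i$ this bound is $O(\ell^{-1/4})$. The quantile coupling is optimal for all $p$ at once. It provides a centred Gaussian variable $\mathsf g_Q$ of variance $\ell^2$, built from $\sum X_i$ and an independent uniform variable, with $\|\sum X_i-\mathsf g_Q\|_p\lesssim\ell^{3/4}$.

The variables $\mathsf g_Q$ are independent. Take a further independent white noise $W'$ and set $W=W'+\ell^{-2}(\mathsf g_Q-W'(Q))$ on $Q$. Then $W$ is a white noise and (c) holds. On each block, $W$ is a function of independent auxiliary variables and of $\eta$ at the points of the block at distance at least $r$ from its boundary. This gives (a) and (b).
\end{proof}

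The noise in Theorem~\ref{thm:main} is $\xi(t,x)=\eps^{-3/2}W(\eps^{-1}x,\eps^{-2}t)$. In the variables $(x,y)$, the stochastic heat equation with initial condition $e^{f/2}$ becomes
\begin{equation}\label{eq:SHE}
\CZ=Z_0+\tfrac\delta2\,G^\nu*(\mathbf 1_{y>0}\,\CZ\,W)\;.
\end{equation}

\subsection{Comparison on one strip}

\begin{proposition}\label{prop:onestep}
Let $f$ be a profile, and let $Z$ and $\CZ$ be given by \eqref{eq:scheme} and \eqref{eq:SHE}. Then $\|Z(z)-\CZ(z)\|_p\lesssim\delta^{1/20}\sw(x)$ for $0\le y\le2T$.
\end{proposition}

\begin{proof}
The Burkholder--Davis--Gundy inequality and the usual bounds on increments of the heat kernel, applied to \eqref{eq:SHE}, give $\|\CZ\|_p\lesssim\sw$, and $\|\CZ(z')-\CZ(z'')\|_p\lesssim\delta\ell\,\sw(x')$ for $|z'-z''|\le4\ell$. In particular $\Delta=\sup_z\|(Z-\CZ)(z)/\sw(x)\|_p$ is bounded.

Fix $z$, and consider the blocks $Q$ that lie between the heights $5\ell$ and $y-\ell$. Let $\sk_Q$ be the average of $G^\nu(z-\cdot)$ over $Q$, and let $z_Q$ be the centre of $Q$ moved down by $2\ell$. We measure kernels on $\{0\le y'\le y\}$ in the norm $|\cdot|_2$ centred at $z$. The step function $\sum\sk_Q\mathbf 1_Q$ has norm $O(T^{1/4})$. It differs from $G^\nu(z-\cdot)$ and from $\theta G^\nu(z-\cdot)$ by $O(\ell)$. Indeed, Poincar\'e's inequality on the blocks gives a contribution $O(\ell^{3/4})$, and the two uncovered layers give $O(\ell^{1/4})$.

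In the formula for $Z_1$ we first replace the kernel by this step function, and then replace $\Gamma_r*Z$ on $Q$ by $Z(z_Q)$. By Lemma~\ref{lem:mart} the errors are $O(\delta\ell\sw)$ and $O(\delta T^{1/4}\cdot\delta\ell\sw)$. The same replacements in \eqref{eq:SHE} have the same cost. Using also Lemma~\ref{lem:apriori}, we obtain
\[
(Z-\CZ)(z)=\frac\delta2\sum_Q\sk_Q\Bigl[(Z-\CZ)(z_Q)\,W(Q)+Z(z_Q)\Bigl(\int_Q\eta-W(Q)\Bigr)\Bigr]
\]
up to an error $O(\delta^{2/3}\sw)$ in $L^p$.

As in Lemma~\ref{lem:mart}, we cut this sum into vertical strips of width about $\sqrt T$. We split each part into four classes according to the parities of the row and column of $Q$. By Lemma~\ref{lem:coupling}(a), each class, listed row by row, is a sum of martingale differences, and $(W(Q),\int_Q\eta)$ is independent of the values at $z_Q$. Burkholder's inequality and Lemma~\ref{lem:coupling}(c) give
\[
\Delta\lesssim\delta T^{1/4}(\Delta+\ell^{-1/4})+\delta^{2/3}\;.
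\]
Since $\delta T^{1/4}\to0$ and $\ell^{-1/4}\le\delta^{1/20}$, the claim follows.
\end{proof}

To restart the construction, we need to know that the Cole--Hopf solution remains regular over long times. The next lemma is proved in Appendix~\ref{app:KPZ}. We write $\sd=|x-x'|+|t-t'|^{1/2}$.

\begin{lemma}\label{lem:regularity}
Let $L\ge1$, and let $\fh$ solve \eqref{eq:KPZ} with an $L$-Lipschitz initial condition. Then, for $t_0\le30L$ and $x_0\in\R$,
\[
\Bigl\|\sup\frac{|\fh(t,x)-\fh(t',x')|}{\sd^{1/4}+\sd}\Bigr\|_p\lesssim L^2\;,
\]
where the supremum runs over $t,t'\in[t_0,t_0+2]$, $|x-x_0|\le1$ and $x'\in\R$.
\end{lemma}

\section{Application to the mean curvature flow}\label{sec:application}

Let $g$ and $\fh$ be as in Theorem~\ref{thm:main}. We set
\[
L=\eps^{-\gamma}=\delta^{-1/1000}\;,\qquad Y=20\,\eps^{-2-\gamma}\;,\qquad\omega(s)=\tau^{-1/8}(s^{1/4}+s)\;,
\]
and $\bar h(x,y)=\fh(\eps^2\max(y,0),\eps x)$. Since $L^2=\delta^{-1/500}$ and $\tau^{-1/8}\asymp\delta^{-1/400}$, Lemma~\ref{lem:regularity} shows that w.o.p.
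\begin{equation}\label{eq:modulus}
|\fh(t,x)-\fh(t',x')|\le\omega(\sd)\qquad\text{for }t\le25L\,,\ |t-t'|\le1\,,\ |x|\le\eps^{-2}\,,\ x'\in\R\;.
\end{equation}

\subsection{Patching the strips}

Let $y_k=kT+5\ell$, $e_0=\delta^{1/250}$, and $e_k=\delta^{1/25}$ for $k\ge1$.

\begin{proposition}\label{prop:global}
With overwhelming probability there is a smooth function $h$ on the rectangle $[-\eps^{-5/2},\eps^{-5/2}]\times[-T/2,Y]$ such that
\begin{align}
|h-\bar h|+|\nabla h|+|\nabla^2h|+|\delta\eta|&\lesssim\delta^{1/250}\;,\label{eq:close}\\
|H[h]-v_\eps|&\lesssim\delta^{4+1/25}+\sum_{k\ge0}e_k\mathbf 1_{[y_k,y_k+1]}(y)\;.\label{eq:residual}
\end{align}
\end{proposition}

\begin{proof}
For $-1\le k\le Y/T$, let
\[
\hat f_k(x)=\inf_{x'}\bigl(\bar h(x',kT)+\omega(\eps|x-x'|)\bigr)\;,
\]
replaced by $0$ if it is infinite. For $k\le0$ it equals $g(\eps x)$. Since $\omega$ is subadditive, $\hat f_k$ has modulus of continuity $\omega(\eps s)\le(s/\sqrt T)^{1/4}+s/\sqrt T$. Its mollification $f_k$ at scale $\delta^{-3/2}$ therefore satisfies \eqref{eq:profile}, and $|f_k-\hat f_k|\le\delta^{1/10}$.

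Let $h_k$ be the field \eqref{eq:scheme} built from $f_k$ on the strip $kT\le y\le(k+2)T$. The function $f_k$ depends only on $W$ below height $kT$. By Lemma~\ref{lem:coupling}(b), we may condition on this noise and treat $f_k$ as a profile. Lemma~\ref{lem:apriori}, Proposition~\ref{prop:defect} and \eqref{eq:HD} show that w.o.p., for all $k$ and $|x|\le\eps^{-5/2}$,
\begin{equation}\label{eq:pieces}
|\delta\eta|+|\nabla h_k|+|\nabla^2h_k|\le\delta^{9/10}\;,\qquad|H[h_k]-v_\eps|\le\delta^{4+1/25}\quad\text{for }y\ge y_k\;.
\end{equation}

We claim that w.o.p.\ $|h_k-\bar h|\lesssim\delta^{1/25}$ on the same set, for $k\ge0$. Let $\CZ_k$ and $\hat\CZ_k$ solve the stochastic heat equation started at height $kT$ from $e^{f_k/2}$ and $e^{\hat f_k/2}$. At any given point, Proposition~\ref{prop:onestep} gives $|h_k-2\log\CZ_k|\le\delta^{1/25}$ w.o.p. Monotonicity gives $|\log\CZ_k-\log\hat\CZ_k|\le\delta^{1/10}$.

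It remains to compare $\hat\CZ_k$ with $e^{\bar h/2}$. The event that \eqref{eq:modulus} holds for $t=t'=k\tau$ depends only on $W$ below height $kT$. On this event $\hat f_k\le\bar h(\cdot,kT)$, with equality for $|x|\le\eps^{-3}$. So $e^{\bar h/2}-\hat\CZ_k$ is nonnegative, and its conditional mean at a point with $|x|\le\eps^{-5/2}$ is at most
\[
e^{\hat f_k(x)/2}\int_{|x'|\ge\eps^{-1}}G^\nu(x',y-kT)\,e^{\omega(\eps|x'|)/2}\,dx'\lesssim e^{\hat f_k(x)/2}\,e^{-1/(C\tau)}\;.
\]
Since $e^{h_k/2}\asymp e^{\hat f_k/2}$, Markov's inequality proves the claim at any given point. A union bound over a unit grid, together with \eqref{eq:modulus} and \eqref{eq:pieces}, makes it uniform.

For $k=-1$ we use Lemma~\ref{lem:apriori} and the Lipschitz bound on $g$. They give, w.o.p.,
\[
|h_{-1}-g(\eps\,\cdot)|\lesssim\delta^{1/250}+\delta^{1/10}+L\tau^{1/2}+L^2\tau\lesssim e_0\;.
\]
By \eqref{eq:modulus}, it follows that $|h_{-1}-\bar h|\lesssim e_0$ for $y\le y_0+1$.

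Set $h=h_{-1}$ for $y\le y_0$. On $[y_k,y_{k+1}]$, $k\ge0$, set $h=\chi(y-y_k)h_{k-1}+(1-\chi(y-y_k))h_k$. On the layer $[y_k,y_k+1]$ we have $|h_k-h_{k-1}|\lesssim e_k$. Hence $|\nabla h|+|\nabla^2h|\lesssim e_k$ there, and $|H[h]-v_\eps|\lesssim e_k$ by \eqref{eq:H}. Outside these layers \eqref{eq:pieces} applies.
\end{proof}

\subsection{Weak solutions and barriers}

In the definition of $\CH[\Phi]$, call a unit vector $\mathbf e$ \emph{admissible} if it is orthogonal to the spatial gradient $\nabla\Phi$. Where $\nabla\Phi=0$, every unit vector is admissible.

\begin{definition}\label{def:weak}
A set $S\subset[0,t_*)\times\R^2$ is a \emph{weak solution} if the following holds for every $\mathcal C^2$ function $\Phi(t,z)$. At a local maximum of $\Phi|_{S^+}$ with $t>0$, one has $\partial_t\Phi+\CH[\Phi]\ge0$ for some admissible $\mathbf e$. At a local minimum of $\Phi|_{S^-}$ with $t>0$, one has $\partial_t\Phi+\CH[\Phi]\le0$ for some admissible $\mathbf e$.
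\end{definition}

This holds when the indicator function of $S$ is a viscosity solution of the level set equation; see \cite[Ch.~5]{Giga}. Such solutions exist for all times if, for instance, $\eta$ and $\nabla\eta$ are bounded. We use neither existence nor uniqueness, but only the following fact.

\begin{lemma}\label{lem:comparison}
Let $\mathbf B\subset\R^2$ be compact, let $t_1\le t_*$ be finite, and let $\Phi$ be a $\mathcal C^2$ function on $[0,t_1]\times\mathbf B$. Suppose that $\partial_t\Phi+\CH[\Phi]\le0$ for all admissible $\mathbf e$, and that $\Phi\le0$ at the points of $S^+$ with $t=0$ or $z\in\partial\mathbf B$. Then $\Phi\le0$ on $S^+\cap([0,t_1)\times\mathbf B)$. The same is true for $S^-$ with all inequalities reversed.
\end{lemma}

\begin{proof}
Otherwise $\Phi-\alpha/(t_1-t)$ has a positive maximum on $S^+\cap([0,t_1)\times\mathbf B)$ for some $\alpha>0$. It is attained with $t>0$ and $z\notin\partial\mathbf B$. At that point $\partial_t\Phi+\CH[\Phi]\ge\alpha/(t_1-t)^2$, which is a contradiction.
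\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work on the event where \eqref{eq:modulus} and Proposition~\ref{prop:global} hold and where $|\delta\eta(z)|\le\frac14+\eps^4|z|$ for all $z\in\R^2$. The last bound holds w.o.p., by a union bound over unit squares. Let $Y'=\delta^{-1/10}Y$, and define $X>0$ by $\delta\cosh(X/Y')=10Y$. Then $X\le\eps^{-2.1}$. We set
\[
\mathbf B=[-X,X]\times[-T/2,Y]\;,\qquad t_1=\min(t_*,Y/10)\;.
\]
On $\mathbf B$, the functions $|g(\eps x)|$, $|\bar h|$ and $|h|$ are at most $\delta^{-3}$, which is much smaller than $T$.

\emph{Step 1: crude bounds.} Let $z_0=(x_0,y_0')$ with $|x_0|\le X$ and $|y_0'|\ge Y$. The disc of radius $R=|y_0'|/2$ around $z_0$ does not meet the graph of $g(\eps\,\cdot)$. On this disc $|a|\le2+2\eps^4|y_0'|$. The function
\[
\Phi=R^2-|z-z_0|^2-(2+2R\sup|a|)\,t
\]
satisfies $\partial_t\Phi+\CH[\Phi]\le0$ there, and $-\Phi$ satisfies the reverse inequality. Moreover $\Phi(t,z_0)>0$ for $t<Y/10$. We apply Lemma~\ref{lem:comparison} on the disc.

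If instead $-Y\le y_0'\le-T/2$, we use $\Phi=(|z-z_0|-2)_+^3-1$ on the disc of radius $3$. There $a\ge\frac12$, so $\CH[\Phi]\ge0$, and the lemma applies to $S^-$. Altogether, for $|x|\le X$ and $t<t_1$,
\begin{equation}\label{eq:crude}
\begin{aligned}
\fu_\eps^+(0,\cdot)\le g\quad&\Longrightarrow\quad S^+\text{ has no point with }y\ge Y\;,\\
\fu_\eps^-(0,\cdot)\ge g\quad&\Longrightarrow\quad S^-\text{ has no point with }y\le-T/2\;.
\end{aligned}
\end{equation}

\emph{Step 2: the barriers.} For a large constant $C_1$, let
\[
\Psi=\delta\cosh(x/Y')\,e^{y/Y'}+C_1\delta^{1/250}+C_1\int_{-T/2}^y\Bigl(\delta^{4+1/25}+\sum_{0\le k\le Y/T}\frac{e_k}{\cosh(s-y_k)}\Bigr)ds\;.
\]
On $\mathbf B$ we have
\[
0<\Psi_y\lesssim\delta^{1/250}\;,\qquad|\Psi_x|+|\Psi_{xy}|+|\Psi_{yy}|\le3\Psi_y\;,\qquad|\Psi_{xx}|\le\Psi_y/Y'\;.
\]
The linear part of \eqref{eq:H} at the origin is $h_{xx}-h_y+\delta\eta$. By \eqref{eq:close} and the mean value theorem,
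\[
H[h+\Psi]\le H[h]-\tfrac12\Psi_y\;,\qquad H[h-\Psi]\ge H[h]+\tfrac12\Psi_y\;.
\]
If $C_1$ is large, \eqref{eq:residual} gives $H[h+\Psi]\le v_\eps\le H[h-\Psi]$. The functions
\[
\Phi^\pm=y-h\mp\Psi-v_\eps t
\]
thus satisfy the differential inequalities of Lemma~\ref{lem:comparison} for $S^\pm$. Both are increasing in $y$.

At the point $y=g(\eps x)$ we have $\eps^2|y|\le\delta$. By \eqref{eq:modulus} and \eqref{eq:close}, $|h(x,y)-y|\lesssim\delta^{1/250}$ there. For large $C_1$ it follows that $\Phi^+\le0\le\Phi^-$ at this point at time $0$. By monotonicity in $y$, the initial condition of Lemma~\ref{lem:comparison} holds under the corresponding hypothesis of the theorem.

On the vertical sides of $\mathbf B$ we have $\Psi\ge5Y$, so $\Phi^+<0<\Phi^-$. Also $\Phi^+<0$ on the bottom side and $\Phi^->0$ on the top side. The remaining side is not met by $S^+$, respectively $S^-$, because of \eqref{eq:crude}. We conclude that $\Phi^+\le0$ on $S^+$, respectively $\Phi^-\ge0$ on $S^-$, inside $[0,t_1)\times\mathbf B$.

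\emph{Step 3: conclusion.} Let $|x|\le\eps^{-2}$ and $t\le\eps^{-2-\gamma}$. The number of strips is $Y/T\lesssim L\delta^{-1/50}$, so
\[
\Psi(x,y)\lesssim\delta^{1/250}+L\delta^{1/25}+L\delta^{-1/50}\delta^{1/25}\lesssim\delta^{1/250}\;.
\]
The heights $y^\pm=v_\eps t+\fh(\eps^2t,\eps x)\pm\eps^\gamma$ lie in $(-T/2,Y)$ and satisfy $\eps^2|y^\pm-t|\lesssim\delta$. By \eqref{eq:modulus} and \eqref{eq:close},
\[
|h(x,y^\pm)-\fh(\eps^2t,\eps x)|\lesssim\delta^{1/250}\;.
\]
Since $\eps^\gamma=\delta^{1/1000}$ is much larger, $\Phi^+(t,x,y^+)>0>\Phi^-(t,x,y^-)$. Step 2, monotonicity in $y$ and \eqref{eq:crude} now give $u^+(t,x)\le y^+$, respectively $u^-(t,x)\ge y^-$.
\end{proof}

\subsection{Convergence to the KPZ equation and to the fixed point}

\begin{proof}[Proof of Theorem~\ref{thm:KPZ}]
Choose Lipschitz functions $g_n^-\le h^0\le g_n^+$ with the following properties. They converge locally uniformly to $h^0$, they are bounded in absolute value by $C'(1+|x|)$ uniformly in $n$, and for each $n$ they enclose $\fu_\eps^\pm(0,\cdot)$ when $\eps$ is small. In the periodic case we take them periodic. Let $\fh_n^\pm$ be the corresponding solutions of \eqref{eq:KPZ}. By Theorem~\ref{thm:main} and monotonicity, w.o.p.\ both $\fu_\eps^\pm$ and $\fh$ lie between $\fh_n^--\eps^\gamma$ and $\fh_n^++\eps^\gamma$ on any compact set.

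Let $\bar g=(C'+1)(1+|x|)$, or $\bar g=0$ in the periodic case. Then $e^{g_n^+/2}-e^{g_n^-/2}\le\alpha_ne^{\bar g/2}$ with $\alpha_n\to0$. By linearity and monotonicity,
\[
e^{\fh_n^+/2}-e^{\fh_n^-/2}\le\alpha_n\bar\CZ\;,
\]
where $\bar\CZ$ is the solution of the stochastic heat equation started from $e^{\bar g/2}$. The processes $\bar\CZ$ and $\fh$ are continuous, and their laws in the moving frame do not depend on $\eps$. Hence $\fh_n^+-\fh_n^-\to0$ locally uniformly in probability, uniformly in $\eps$. This proves the first claim. The argument applies equally to a solution with finite lifespan, up to that lifespan.

A classical solution can be continued as long as its slope stays bounded \cite{LSU}. Let $t_0$ be the first time at which $\max|u_x|=2$, and suppose that $t_0\le\eps^{-2}\mathsf t$ for a fixed $\mathsf t$. The slope solves
\[
\partial_tu_x=\partial_x\Bigl(\frac{\partial_xu_x}{1+u_x^2}+a(x,u)\sqrt{1+u_x^2}\Bigr)\;.
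\]
With probability tending to $1$, we have $|a|\le2$ and $|\nabla a|\le\delta^{1/2}$ along the curve up to time $t_0$. The maximum principle then gives $t_0\ge1$. On $[t_0-1,t_0]$ the equation is uniformly parabolic and in divergence form, with bounded data. The De Giorgi--Nash estimate \cite[Ch.~III, \S10]{LSU} bounds a H\"older norm of $u_x(t_0,\cdot)$ by a universal constant. So $u(t_0,\cdot)$ varies by a fixed positive amount over an interval of length at most $1$. By the first claim and the continuity of $\fh$, the probability of this tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FP}]
We use the following result \cite[Thm.~1.8]{Wu}. Let $\mathfrak f$ be continuous with $\mathfrak f(x)\le C(1+|x|)$. Let $\mathsf H$ solve $\partial_t\mathsf H=\frac12\partial_x^2\mathsf H+\frac12(\partial_x\mathsf H)^2+\xi$ with initial condition $\lambda\mathfrak f(x/2\lambda^2)$. Then, as $\lambda\to\infty$,
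\[
\lambda^{-1}\bigl(\mathsf H(2\lambda^3t,2\lambda^2x)+\lambda^3t/12\bigr)
\]
converges in law, locally uniformly on $(0,\infty)\times\R$, to the KPZ fixed point started from $\mathfrak f$.

By scaling, $\fh(t,x-\nu t)$ has the law of $2\mathsf H(t/32,x/8)$ when the initial conditions match. Take $\lambda=\Lambda/4$, and let $\fh$ start from $\frac\Lambda2\mathfrak f(x/\Lambda^2)$. Let $\mathfrak v$ be obtained from $\fh$ by the formula that defines $\mathfrak v^\pm_\eps$. Then $\mathfrak v$ converges to the fixed point.

Given $\alpha>0$, choose a Lipschitz function $\mathfrak f_\alpha$ with $|\mathfrak f_\alpha-\mathfrak f|\le\alpha$. For small $\eps$, Theorem~\ref{thm:main} applies to $g^\pm=\frac\Lambda2(\mathfrak f_\alpha(x/\Lambda^2)\pm2\alpha)$, and these functions enclose $\fu_\eps^\pm(0,\cdot)$. By monotonicity, the solutions of \eqref{eq:KPZ} started from $g^\pm$ stay within $3\alpha\Lambda/2$ of $\fh$. Since $\Lambda^3\le\eps^{-3\gamma/4}$, we obtain $|\mathfrak v_\eps^\pm-\mathfrak v|\le3\alpha+\eps^\gamma$ w.o.p.\ on any compact set. As $\alpha$ is arbitrary, the convergence follows. The one-point law for $\mathfrak f=0$ is given in \cite{MQR}.
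\end{proof}

\appendix

\section{Computation of the constants}\label{app:constants}

We identify the constants $c_2$ and $\nu$ of \eqref{eq:V1} and \eqref{eq:A1}. The identity \eqref{eq:V1} was derived by finitely many substitutions of \eqref{eq:rule1} and \eqref{eq:rule2}. It therefore holds modulo $\delta^4$ for a formal power series $h=\delta h_1+\delta^2h_2$ with smooth coefficients whose moments grow polynomially, provided that $\nabla D$ vanishes modulo $\delta^3$. If the coefficients are adapted, the first two terms on the right of \eqref{eq:V1} have mean zero at each order in $\delta$.

Let $\varphi=G*((1-\chi(y))\eta)$. For $s\in\R$ take
\[
h=\delta(sx+\varphi)+\delta^2(s\varphi_1+\varphi_2)\;,
\]
where
\[
\varphi_1=G*(\varphi_x+2\varphi_{xy})\;,\qquad\varphi_2=G*\bigl(\tfrac12\varphi_x^2+2\varphi_x\varphi_{xy}-\eta\varphi_y\bigr)\;.
\]
By \eqref{eq:D}, the defect is constant modulo $\delta^3$ for $y\ge1$. We take the expectation of \eqref{eq:V1} at $x=0$ and a large height. Comparing the coefficients of $\delta^2$ and of $s\delta^3$, and using \eqref{eq:A1}, we find
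\[
c_2=\E\,\eta\bigl(\tfrac12\varphi-\varphi_y\bigr)\;,\qquad\nu=\E\,\eta\bigl(\varphi_x+\tfrac12\varphi_1-\partial_y\varphi_1\bigr)\;.
\]
The cutoff in $\varphi$ plays no role here, because $\sC$ vanishes for $|y|\ge r$. Now $G*G=yG$ and $(\frac12-\partial_y)(1+2\partial_y)=\frac12(1-4\partial_y^2)$. Since $\sC(-z)=\sC(z)$, we also have $\E[\eta\,(\sk*\partial^\beta\eta)]=(-1)^{|\beta|}\int\sk\,\partial^\beta\sC$. These three identities give \eqref{eq:constants}.

\section{Estimates on the Cole--Hopf solution}\label{app:KPZ}

\begin{proof}[Proof of Lemma~\ref{lem:regularity}]
Passing to the moving frame, we may assume that $\nu=0$. Let $P_t=e^{t\partial_x^2}$, $\CZ=e^{\fh/2}$, $\CZ_0=\CZ(0,\cdot)$ and $U(t,x)=\CZ(t,x)/P_t\CZ_0(x)$. The bounds in the first two steps are uniform over all positive initial conditions of at most exponential growth.

\emph{Step 1.} For $t\le4$ we have
\begin{equation}\label{eq:short}
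\|U(t,x)-1\|_p\lesssim t^{1/4}\;.
\end{equation}
Indeed, the probability density $x'\mapsto G(x-x',t-s)P_s\CZ_0(x')/P_t\CZ_0(x)$ is a mixture of marginals of Brownian bridges. Its squared $L^2$ norm, after periodisation if $\sP<\infty$, is thus $O(\sqrt{t/(s(t-s))})$. The mild equation and the Burkholder--Davis--Gundy inequality give
\[
\sup_x\|U(t,x)-1\|_p^2\lesssim\int_0^t\sqrt{\frac t{s(t-s)}}\;\sup_x\|U(s,x)\|_p^2\,ds\;.
\]
Applying this bound along the Picard iteration yields \eqref{eq:short}.

\emph{Step 2.} We show that
\begin{equation}\label{eq:logU}
\|\log U(t,x)\|_p\lesssim(1+t)^2\quad\text{for all }t\;,\qquad\|\log U(t,x)\|_p\lesssim t^{1/4}\quad\text{for }t\le4\;.
\end{equation}
The upper tail is controlled by $\E\,U=1$. For the lower tail, take an integer $n\ge2+t$, and let $t_j=jt/n$ and $q_j=\sup_x\P(U(t_j,x)<(2n)^{-j})$. We have
\[
\frac{P_{t/n}\CZ(t_j,\cdot)(x)}{P_{t_{j+1}}\CZ_0(x)}=\int U(t_j,x')\,\pi(dx')
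\]
for a deterministic probability measure $\pi$. By Markov's inequality, the set where $U(t_j,\cdot)\ge(2n)^{-j}$ has $\pi$-measure at least $1/n$, except with probability $q_j/(1-1/n)$. By \eqref{eq:short} and the Markov property, $\CZ(t_{j+1},x)\ge\frac12P_{t/n}\CZ(t_j,\cdot)(x)$, except with probability $C_p(t/n)^{p/4}$. Hence $q_{j+1}\le q_j/(1-1/n)+C_p(t/n)^{p/4}$, and
\[
\P\bigl(\log U(t,x)<-n\log2n\bigr)=q_n\lesssim n\,(t/n)^{p/4}\;.
\]
For $n\ge(2+t)^{3/2}$ the right side is $O(n^{1-p/12})$, with $p$ arbitrary. This gives the first bound in \eqref{eq:logU}. The second follows from the first, \eqref{eq:short} and H\"older's inequality, since $|\log U|\le2|U-1|$ when $|U-1|\le\frac12$.

\emph{Step 3.} Because $\log\CZ_0$ is $L$-Lipschitz, so is $\log P_t\CZ_0$, and
\begin{equation}\label{eq:det}
|\log P_t\CZ_0(x)-\log P_{t'}\CZ_0(x')|\lesssim L^2\,\sd\qquad\text{for }|t-t'|\le4\;.
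\end{equation}
For $s\lesssim L$ let $F_s(\sigma,x)=\log P_\sigma\CZ(s,\cdot)(x)$. By \eqref{eq:logU} and the Markov property,
\begin{equation}\label{eq:F}
\|\log\CZ(s+\sigma,x)-F_s(\sigma,x)\|_p\lesssim\sigma^{1/4}\qquad\text{for }\sigma\le4\;.
\end{equation}
Together with \eqref{eq:logU} and \eqref{eq:det}, this shows that increments of $F_s$ over bounded distances, within $\sigma\le4$, are $O(L^2)$ in $L^p$.

The function $F_s(\sigma,x')+(x'-x)^2/4\sigma$ is convex in $x'$, and $F_s(\sigma,x)+\frac12\log\sigma$ is convex in $1/\sigma$. Both are logarithms of Laplace transforms. We bound their derivatives by the difference quotients at $x\pm\sqrt\sigma$, and at $\sigma/2$ and $2\sigma$. This gives, for $\sigma\le2$,
\begin{equation}\label{eq:dF}
\|\partial_xF_s(\sigma,x)\|_p\lesssim L^2\sigma^{-1/2}\;,\qquad\|\partial_\sigma F_s(\sigma,x)\|_p\lesssim L^2\sigma^{-1}\;.
\end{equation}

\emph{Step 4.} Let $t\le t'$ and $\sd\le1$, and put $\sigma=\sd^{4/3}$. If $t\ge\sigma$, we use \eqref{eq:F} and \eqref{eq:dF} with $s=t-\sigma$. If $t<\sigma$, we use \eqref{eq:F} with $s=0$ and \eqref{eq:det}. In both cases
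\[
\|\fh(t,x)-\fh(t',x')\|_p\lesssim\sigma^{1/4}+L^2(\sd\sigma^{-1/2}+\sd^2\sigma^{-1})\lesssim L^2\sd^{1/3}\;.
\]
Kolmogorov's criterion gives the claim for $\sd\le1$.

It also shows, with \eqref{eq:logU} and \eqref{eq:det}, that the supremum of $|\log U|$ over a box of bounded size is $O(L^2)$ in $L^p$. Summing $p$-th powers over boxes, we get the same bound for $\sup|\log U(t',x')|/(1+|x'-x_0|)$, taken over $t'\in[t_0,t_0+2]$ and $x'\in\R$. Since $\fh=2\log U+2\log P_t\CZ_0$, the claim for $\sd\ge1$ follows from \eqref{eq:det}.
\end{proof}

\end{document}
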